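\documentclass{article}

\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=*,label={(\arabic*)}}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\DeclareFontFamily{T1}{cbgreek}{}
\DeclareFontShape{T1}{cbgreek}{m}{n}{<-6> grmn0500 <6-7> grmn0600 <7-8> grmn0700 <8-9> grmn0800 <9-10> grmn0900 <10-12> grmn1000 <12-17> grmn1200 <17-> grmn1728}{}
\DeclareSymbolFont{quadratics}{T1}{cbgreek}{m}{n}
\DeclareMathSymbol{\Qoppa}{\mathord}{quadratics}{21}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newtheorem*{quest*}{Question}
\newtheorem*{warn*}{Warning}
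\newtheorem*{convs*}{Conventions}

\newcommand{\C}{\mathcal C}
\newcommand{\J}{\mathcal J}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\B}{\mathrm B}
\newcommand{\D}{\mathrm D}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbS}{\mathbb S}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\nor}{\mathrm{nor}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Catp}{\mathrm{Cat}^{\mathrm p}_\infty}
\newcommand{\Lnf}{L_n^f}
\newcommand{\LTn}{L_{T(n)}}
\newcommand{\Eone}{\mathbf E_1}
\newcommand{\Einf}{\mathbf E_\infty}
\newcommand{\half}{[\tfrac12]}
\DeclareMathOperator{\LL}{L}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Pn}{Pn}
\DeclareMathOperator{\Ar}{Ar}
\DeclareMathOperator{\Nor}{Nor}
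\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title{Purity at a Single Height in Hermitian K-Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article we compute the $T(n)$-local $\LL$-theory of an arbitrary Poincar\'e category, for $n\geq1$ at the prime $2$ and for $n\geq2$ at every prime. It is the $C_2$-homotopy fixed points of the localised tensor square of the linear part. We deduce a purity theorem which involves only the height $n$ and holds for all Poincar\'e structures, strengthening Levin's theorem for quadratic structures. In the remaining cases there is one further summand, which depends only on the rationalised category. As applications, we prove blueshift for symmetric $\LL$-theory, identify the obstruction to the chromatic homotopy limit problem, and answer questions of Land and of Levin. Finally, we show that $2$-local quadratic $\LL$-theory is always built from Eilenberg--Mac\,Lane spectra by colimits, but that it need not be Eilenberg--Mac\,Lane or periodic: it can have the Brown--Comenetz dual of the sphere as a retract.
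\end{abstract}

\tableofcontents

\section{Introduction}

Chromatic homotopy theory studies a spectrum one periodicity at a time. Fix a prime $p$. For $n\geq1$ let $T(n)$ be the telescope of a $v_n$-self map of a finite $p$-local spectrum of type $n$. Put $T(0)=H\bbQ$, and write $\Lnf$ for localisation at $T(0)\oplus\cdots\oplus T(n)$.

\begin{defn}
A spectrum has \emph{height $\leq n$} if it is $T(i)$-acyclic for every $i>n$. It has \emph{height exactly $n$} if in addition it is not $T(n)$-acyclic.
\end{defn}

Algebraic $\K$-theory raises the height of an $\Einf$-ring by one \cite{BSY22}. The upper bound in this redshift theorem comes from \emph{purity} \cite{LMMT24,CMNN24}: for $n\geq2$ and any $\Eone$-ring $A$, the map $A\to L_{T(n-1)\oplus T(n)}A$ induces an equivalence on $\LTn\K$. In the Hermitian setting, Grothendieck--Witt theory sits in a fibre sequence
\begin{equation}\label{eq: fundamental}
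\K(\C)_{hC_2}\longrightarrow\GW(\C,\Qoppa)\longrightarrow\LL(\C,\Qoppa)
\end{equation}
by \cite{CDHII}, so it is the last term that remains to be understood.

\begin{quest*}
On which part of a Poincar\'e category does $\LTn\LL$ depend, and how?
\end{quest*}

\subsection{Recollections}

We use the language of \cite{CDHI}.

\begin{defn}
A \emph{Poincar\'e category} is a small stable category $\C$ with a reduced $2$-excisive functor $\Qoppa\colon\C^\op\to\Sp$ whose symmetric bilinear part has the form $\B(x,y)=\map(x,\D y)$ for an equivalence $\D\colon\C^\op\to\C$. Its \emph{linear part} is the exact functor $\Lambda$ in the fibre sequence
\[
\B(x,x)_{hC_2}\longrightarrow\Qoppa(x)\xrightarrow{\ \ell\ }\Lambda(x).
\]
The norm of $\B(x,x)$ factors through a natural map $\Qoppa(x)\to\B(x,x)^{hC_2}$, and we write $b\colon\Qoppa(x)\to\B(x,x)$ for the underlying map.
\end{defn}

The \emph{quadratic} and \emph{symmetric} structures with duality $\D$ are $\Qoppa^q(x)=\B(x,x)_{hC_2}$ and $\Qoppa^s(x)=\B(x,x)^{hC_2}$. Their linear parts are $0$ and $\B(x,x)^{tC_2}$, and their $\LL$-spectra are written $\LL^q(\C)$ and $\LL^s(\C)$. \emph{Normal $\LL$-theory} $\LL^\nor(\C,\Qoppa)$ is the cofibre of $\LL^q(\C)\to\LL(\C,\Qoppa)$. We identify $\Ind(\C)$ with the category of exact functors $\C^\op\to\Sp$, so that $\Lambda\in\Ind(\C)$.

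\begin{defn}
Let $\langle-,-\rangle\colon\Ind(\C)\times\Ind(\C)\to\Sp$ be the functor which preserves colimits in each variable and extends the symmetric functor $(x,y)\mapsto\B(\D x,\D y)\simeq\map(\D x,y)$. The \emph{square of the linear part} is the spectrum with $C_2$-action
\[
\Theta(\C,\Qoppa)=\langle\Lambda,\Lambda\rangle .
\]
\end{defn}

For $x\in\C$ and $v\in\Ind(\C)$ we have $\langle x,v\rangle\simeq v(\D x)$. In particular $\Theta$ is a colimit of values of $\Lambda$.

\begin{exam}
Let $A$ be an $\Eone$-ring with anti-involution, and let $\Qoppa$ be a Poincar\'e structure on $\Perf(A)$ with the associated duality. Then $\Lambda=\map_A(-,N)$ for an $A$-module $N$, and $\Theta=N\otimes_AN$ with the flip action. This is the expression found in \cite{DMPR21} for the geometric fixed points of real topological Hochschild homology.
\end{exam}

\begin{rem}\label{rem: induced}
Left Kan extension $f_!$ along an exact functor commutes with taking linear and bilinear parts \cite[Proposition 1.4.3]{CDHI}. Hence if $f\colon\C\to\C'$ is a functor of stable categories with duality, a Poincar\'e structure $\Qoppa$ on $\C$ \emph{induces} one on $\C'$, namely the pushout of $f_!\Qoppa\leftarrow f_!\Qoppa^q_{\C}\to\Qoppa^q_{\C'}$. It has the given duality, and its linear part is $f_!\Lambda$.
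\end{rem}

Lastly, $\C_\bbQ$ denotes the Verdier quotient of $\C$ by the objects whose identity map has finite order. It inherits the duality, and its mapping spectra are $\map_\C(x,y)\otimes\bbQ$.

\subsection{Main Results}

Two papers precede this one. Land \cite{Lan22} determined the chromatic localisations of the genuine $\LL$-spectra of discrete rings, and showed that the $\LL$-theory of connective rings does not redshift. Levin \cite{Lev25} treats arbitrary rings with anti-involution at $p=2$. His main theorem says that $A\to\Lnf A$, and for $n\geq1$ also $A\to L_{T(1)\oplus\cdots\oplus T(n)}A$, induce equivalences on $T(n)$-local \emph{quadratic} $\LL$-theory. He deduces that $\LTn\LL^q$ vanishes on idempotent complete categories for $n\geq1$, and that $\LTn\LL$ vanishes on $T(n)$-acyclic rings. At positive heights his results are therefore vanishing theorems. Our main theorem determines $\LTn\LL$ whether or not it vanishes.

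Call the pair $(p,n)$ \emph{admissible} if $n\geq2$, or if $n=1$ and $p=2$.

\begin{thmx}\label{thm: A}
For every Poincar\'e category there is a natural map $\theta\colon\LL(\C,\Qoppa)\to\Theta(\C,\Qoppa)^{hC_2}$ with the following properties.
\begin{enumerate}
\item If $(p,n)$ is admissible, then $\theta$ and the norm induce equivalences
\[
\LTn\LL(\C,\Qoppa)\simeq\bigl(\LTn\Theta(\C,\Qoppa)\bigr)^{hC_2}\simeq\LTn\bigl(\Theta(\C,\Qoppa)_{hC_2}\bigr).
\]
\item Rationalisation and $\theta$ induce an equivalence
\[
\LL(\C,\Qoppa)\half\simeq\LL^q(\C_\bbQ)\half\oplus\bigl(\Theta(\C,\Qoppa)\half\bigr)^{hC_2}.
\]
\end{enumerate}
\end{thmx}

Part (2) covers all the pairs which are not admissible, since for these $2$ is invertible $T(n)$-locally. We obtain a purity theorem at every prime and height.

\begin{thmx}[Purity]\label{thm: B}
Let $f\colon(\C,\Qoppa)\to(\C',\Qoppa')$ be a Poincar\'e functor. Suppose that $f$ is a $T(n)$-equivalence on mapping spectra and that $f_!\Lambda\to\Lambda'$ is objectwise a $T(n)$-equivalence. If $(p,n)$ is not admissible, suppose also that $\C_\bbQ\to\C'_\bbQ$ is an equivalence after idempotent completion. Then $\LL(f)$ is a $T(n)$-equivalence.

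In particular, let $(p,n)$ be admissible, let $A$ be an $\Eone$-ring with anti-involution, and let $\Qoppa$ be any Poincar\'e structure with the associated duality. If $\Qoppa'$ is the induced structure, then
\[
\LTn\LL(\Perf(A),\Qoppa)\xrightarrow{\ \simeq\ }\LTn\LL(\Perf(\LTn A),\Qoppa').
\]
\end{thmx}

This contains \cite[Theorem A]{Lev25}, where both linear parts are zero. Applied to $A\to A[\frac1p]$ for a $K(1)$-acyclic ring $A$, it shows that inverting $p$ does not change $K(1)$-local $\LL$-theory. Land proved this for connective $A$ and asked about the general case \cite[Remark 12]{Lan22}; for $p=2$ the answer already follows from \cite{Lev25}.

\begin{warn*}
The admissible range cannot be enlarged. For the quadratic structure on $\Perf(\bbZ)$ we have $\Theta=0$, whereas $\LL^q(\bbZ)\half\simeq\KO\half$.
\end{warn*}

One ingredient of Theorem \ref{thm: A} is the following integral refinement of Levin's vanishing theorem.

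\begin{thmx}\label{thm: C}
Let $\C$ be a small stable category with duality.
\begin{enumerate}
\item $\LL^q(\C)$ lies in the localising subcategory of $\Sp$ generated by $H\bbZ$ and $\KO\half$. Consequently $\LL^q(\C)_{(2)}$ lies in the localising subcategory generated by $H\bbZ$.
\item The map $\LL^q(\C)\to\LL^q(\C_\bbQ)$ is an equivalence after inverting $2$.
\end{enumerate}
\end{thmx}

For a discrete ring, and hence for a connective one, more is true: $\LL^q$ is $4$-periodic, and $2$-locally it is a sum of Eilenberg--Mac\,Lane spectra by Taylor and Williams \cite{TW79}. The strongest form of Levin's theorem would assert the same for all rings. This is false. Let $I$ be the $2$-primary Brown--Comenetz dual of the sphere, so that $[Y,I]=\Hom(\pi_0Y,\bbZ/2^\infty)$.

\begin{thmx}\label{thm: D}
Let $\T\simeq\Perf(\End(H\bbF_2))$ be the thick subcategory of $\Sp$ generated by $H\bbF_2$, with the duality $\map(-,I)$. Then $I$ is a retract of $\LL^q(\T)$. In particular, every nonzero element of $\pi_*\bbS_{(2)}$ acts nontrivially on $\LL^q_*(\T)$. The groups $\LL^q_*(\T)$ are not periodic, with any period.
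\end{thmx}

We turn to the consequences of Theorem \ref{thm: A}. For the Tate structure on an $\Einf$-ring $A$ we have $\Theta=A$ with trivial action. In the admissible range its $T(n)$-local $\LL$-theory is thus $(\LTn A)^{BC_2}$, which explains the whiteshift theorem of \cite{Lev25}. Symmetric $\LL$-theory behaves differently.

\begin{thmx}[Blueshift]\label{thm: E}
Let $p=2$ and $n\geq1$.
\begin{enumerate}
\item If the mapping spectra of $\C$ are $\Lnf$-local, then $\LL^s(\C)$ has height $\leq n-1$.
\item Let $A$ be an $\Einf$-ring with the trivial involution. Then $\LL^s(A)$ is $T(n)$-acyclic if and only if $A^{tC_2}$ is. If $A$ is $\Lnf$-local of height exactly $n$, then $\LL^s(A)$ has height exactly $n-1$.
\end{enumerate}
\end{thmx}
\begin{proof}
(1) Let $V$ be finite of type $m\geq n$. Then $V\otimes\B(x,x)$ is $T(m)$-local, so its Tate construction $V\otimes\B(x,x)^{tC_2}$ is $T(m)$-acyclic by Kuhn's theorem \cite{Kuh04}. Hence the values of $\Lambda$ are $T(m)$-acyclic, and so is $\Theta$. Now apply Theorem \ref{thm: A}(1).

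(2) The linear part is represented by $N=A^{tC_2}$, which is an $\Einf$-$A$-algebra through the Tate-valued Frobenius \cite[\S3.2]{CDHI}. If $N$ is $T(n)$-acyclic, so is $\Theta=N\otimes_AN$. Conversely, the unit and the multiplication exhibit $N$ as a retract of $(N\otimes_AN)_{hC_2}$. This proves the first claim.

For the second, by (1) and the two parts of Theorem \ref{thm: A}, it is enough to see that $A^{tC_2}$ is not $T(n-1)$-acyclic. By \cite{BSY22}, $A$ admits an $\Einf$-map to a Lubin--Tate theory $E$ of height $n$, so it suffices to treat $E^{tC_2}$. This case is classical. The ring $\pi_0E^{tC_2}=(E_0[[t]]/[2](t))[t^{-1}]$ is flat over $E_0$. Its fibre at a point of height $n-1$ is nonzero, since there the Weierstrass polynomial of $[2](t)$ has degree $2^n$ and vanishes at $0$ only to order $2^{n-1}$.
\end{proof}

Levin solves the $T(n)$-local homotopy limit problem for categories with $T(n)$-acyclic mapping spectra. We can identify the obstruction in general.

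\begin{thmx}\label{thm: F}
If $(p,n)$ is admissible, there is a natural splitting
\[
\LTn\GW(\C,\Qoppa)\simeq\bigl(\LTn\K(\C)\bigr)^{hC_2}\oplus\bigl(\LTn\Theta(\C,\Qoppa)\bigr)^{hC_2}.
\]
Thus $\LTn\GW(\C,\Qoppa)\to(\LTn\K(\C))^{hC_2}$ is an equivalence if and only if $\Theta(\C,\Qoppa)_{hC_2}$ is $T(n)$-acyclic. This holds for the symmetric structure on every category with $\Lnf$-local mapping spectra.
\end{thmx}
\begin{proof}
The composite $\K(\C)_{hC_2}\to\GW(\C,\Qoppa)\to\K(\C)^{hC_2}$ is the norm \cite{CDHII}. By \cite{Kuh04} it induces an equivalence $\LTn(\K(\C)_{hC_2})\simeq(\LTn\K(\C))^{hC_2}$. So \eqref{eq: fundamental} splits $T(n)$-locally, and Theorem \ref{thm: A} identifies the other summand. The last claim follows from the proof of Theorem \ref{thm: E}(1), which shows at any prime that $\Theta$ is $T(n)$-acyclic.
\end{proof}

Finally, it is asked in \cite[\S1.2]{Lev25} whether $\LTn\LL$ satisfies descent for actions of $\pi$-finite $2$-groups in general. The answer is yes for colimits. For limits it is yes under the hypothesis of $\Lnf$-locality, familiar from $\K$-theory \cite{CMNN24,BMCSY23}, and no without it.

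\begin{thmx}[Descent]\label{thm: G}
Let $(p,n)$ be admissible, and let $(\C_s,\Qoppa_s)_{s\in S}$ be a diagram of Poincar\'e categories indexed by a space $S$.
\begin{enumerate}
\item The map $\colim_s\LL(\C_s,\Qoppa_s)\to\LL(\colim_s(\C_s,\Qoppa_s))$ is a $T(n)$-equivalence.
\item Suppose that $S$ is $\pi$-finite and that each $\C_s$ is idempotent complete with $\Lnf$-local mapping spectra. Then $\LTn\LL(\lim_s(\C_s,\Qoppa_s))\to\lim_s\LTn\LL(\C_s,\Qoppa_s)$ is an equivalence.
\item For $p=2$, $S=BC_2$ and every $n\geq1$, statement (2) fails if $\Lnf$ is replaced by $L_{n+1}^f$.
\end{enumerate}
\end{thmx}

Like \cite{Lan22} and \cite{Lev25}, we use a formula for normal $\LL$-theory announced by Harpaz, Nikolaus and Shah \cite{HNS}, stated below as Theorem \ref{thm: normal}. The formula is theirs. Since their paper has not yet appeared, we prove it in Appendix \ref{appendix}.

\begin{convs*}
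All categories are $\infty$-categories, and $\map$ denotes the mapping spectrum. Poincar\'e categories form the category $\Catp$, and they are not assumed to be idempotent complete. A localising subcategory is a stable subcategory closed under colimits.
\end{convs*}

\section{Normal and Quadratic L-Theory}

We collect the properties of $\LL$-theory that we need. A \emph{Poincar\'e--Verdier sequence} is a Verdier sequence of Poincar\'e functors in which the first structure is restricted, and the last is left Kan extended, from the middle one. The Poincar\'e category $\rho_k(\C,\Qoppa)$ consists of contravariant diagrams $U\mapsto z_U$ in $\C$ on the poset of nonempty subsets $U\subseteq[k]$, with the structure $z\mapsto\lim_U\Qoppa(z_U)$. This limit is finite, so the linear and bilinear parts are given by the corresponding limits. We write $\Pn$ for the space of Poincar\'e objects.

\begin{enumerate}[label={(L\arabic*)}]
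\item\label{L1} $\LL$ sends Poincar\'e--Verdier sequences to fibre sequences, preserves filtered colimits, and vanishes on metabolic and hyperbolic categories. Moreover $\Omega^\infty\LL(\C,\Qoppa)=|\Pn\rho_\bullet(\C,\Qoppa)|$, and the simplicial spectrum $\LL(\rho_\bullet(\C,\Qoppa))$ is constant \cite[\S\S3.6, 4.4]{CDHII}.
\item\label{L2} If $\C^\natural$ is the idempotent completion of $\C$, then the cofibre of $\LL^q(\C)\to\LL^q(\C^\natural)$ is $H(\K_0(\C^\natural)/\K_0(\C))^{tC_2}$. This is the Ranicki--Rothenberg sequence \cite{CDHIV}.
\item\label{L3} If $R$ is a connective $\Eone$-ring and $M$ is an invertible module with involution which is free of rank one, then $\LL^q(R;M)\simeq\LL^q(\pi_0R;\pi_0M)$. This is the algebraic $\pi$-$\pi$-theorem \cite[\S1.2]{CDHIII}.
\item\label{L4} The quadratic $\LL$-theory of a discrete algebra over $k=\bbZ$ or $\bbZ/m$ is a module over $\LL^s(k)$. The spectrum $\LL^s(\bbZ)_{(2)}$ is an $H\bbZ$-module, and $\LL^s(\bbZ)\half\simeq\KO\half$. See \cite{Ran92,TW79} and the proof of \cite[Theorem 1]{Lan22}.
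\end{enumerate}

We also use that $\Catp$ is semiadditive \cite[\S6.1]{CDHI}. Thus functors from $\Catp$ to spaces which preserve finite products, and all transformations between them, lift uniquely to $\Einf$-monoids.

\subsection{The Square of the Linear Part}

A Poincar\'e functor $f\colon(\C,\Qoppa)\to(\C',\Qoppa')$ gives symmetric maps $\langle u,v\rangle\to\langle f_!u,f_!v\rangle$ and a map $f_!\Lambda\to\Lambda'$. These make $\Theta$ a functor on $\Catp$.

\begin{lem}\label{lem: theta}
Let $f\colon(\C,\Qoppa)\to(\C',\Qoppa')$ be a Poincar\'e functor.
\begin{enumerate}
\item For $u\in\Ind(\C)$ and $v\in\Ind(\C')$, the natural map $\langle u,f^*v\rangle\to\langle f_!u,v\rangle$ is an equivalence.
\item Let $E$ be a spectrum. If $f$ is an $E$-equivalence on mapping spectra and $f_!\Lambda\to\Lambda'$ is objectwise an $E$-equivalence, then $\Theta(f)$ is an $E$-equivalence.
\end{enumerate}
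\end{lem}
\begin{proof}
(1) Both sides preserve colimits in $u$. For $u=x\in\C$ the map is the equivalence $v(f\D x)\simeq v(\D fx)$.

(2) The map $\langle u,v\rangle\to\langle f_!u,f_!v\rangle$ is an $E$-equivalence for $u,v\in\C$, and hence for all $u$ and $v$. Since $\langle u',v'\rangle$ is a colimit of values of $v'$, the pairing on $\C'$ takes objectwise $E$-equivalences in the second variable to $E$-equivalences. By symmetry the same holds in the first. So both maps in $\langle\Lambda,\Lambda\rangle\to\langle f_!\Lambda,f_!\Lambda\rangle\to\langle\Lambda',\Lambda'\rangle$ are $E$-equivalences.
\end{proof}

Let $\J=\C_{/\Lambda}$ be the category of pairs $(y,\gamma)$ with $y\in\C$ and $\gamma\in\Omega^\infty\Lambda(y)$. It is filtered, and $\Lambda=\colim_\J y$ in $\Ind(\C)$. Each pair gives a map $\gamma_*\colon\B(\D y,\D y)\simeq\map(\D y,y)\to\Lambda(\D y)$.

\begin{defn}
We set
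\[
\N(y,\gamma)=\fib\bigl(\ell-\gamma_*b\colon\Qoppa(\D y)\to\Lambda(\D y)\bigr),\qquad
\N(\C,\Qoppa)=\colim_{(y,\gamma)\in\J}\N(y,\gamma),
\]
and $\Gamma(\C,\Qoppa)=\colim_\J\Qoppa(\D y)$. Both $\N$ and $\Gamma$ are functors on $\Catp$.
\end{defn}

Since $\J$ is filtered, $\Theta\simeq\colim_\J\B(\D y,\D y)$ equivariantly. The maps $\gamma_*\colon\langle y,y\rangle\to\langle y,\Lambda\rangle$ identify this with $\colim_\J\Lambda(\D y)$. We therefore have natural fibre sequences
\begin{equation}\label{eq: two sequences}
\Theta_{hC_2}\longrightarrow\Gamma\xrightarrow{\ \ell\ }\Theta,\qquad\qquad
\N\longrightarrow\Gamma\xrightarrow{\ \ell-b\ }\Theta .
\end{equation}
The map $b$ lifts to a map $\tilde b\colon\Gamma\to\Theta^{hC_2}$ whose restriction to $\Theta_{hC_2}$ is the norm.

\begin{thm}[Harpaz--Nikolaus--Shah]\label{thm: normal}
There is a natural equivalence $\LL^\nor(\C,\Qoppa)\simeq\N(\C,\Qoppa)$.
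\end{thm}

A version for rings is quoted in the proof of \cite[Theorem 13]{Lan22}, and the corresponding equaliser formula for real topological cyclic homology is proved in \cite{DMP24}. The case of the sphere spectrum is due to Weiss and Williams \cite{WW14}.

\subsection{An Additive Resolution}

The idea of resolving a stable category by additive ones comes from \cite{LMMT24}, and was carried over to $\LL$-theory in \cite{Lev25}. We need only a retraction, which can be read off from the $\rho$-construction.

Let $W\C$ be the stable envelope of the additive category underlying $\C$. It is generated as a stable category by objects $jx$ for $x\in\C$, with $\map(jx,jy)=\tau_{\geq0}\map(x,y)$. By \cite[Theorem 2.19]{BGMN22}, restriction along $j$ identifies reduced $2$-excisive functors $(W\C)^\op\to\Sp$ with reduced functors $\C^\op\to\Sp$ whose cross effect is biadditive. Let $\widetilde\Qoppa$ correspond to $\tau_{\geq0}\Qoppa$. Its bilinear part on generators is $\tau_{\geq0}\B(x,y)=\map(jx,j\D y)$, so $W(\C,\Qoppa)=(W\C,\widetilde\Qoppa)$ is a Poincar\'e category; compare \cite{HS21} and \cite[\S2]{Lev25}.

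The functor $W\colon\Catp\to\Catp$ preserves finite products. The identity of $\C$ and the map $\tau_{\geq0}\Qoppa\to\Qoppa$ extend to a natural Poincar\'e functor $\epsilon\colon W(\C,\Qoppa)\to(\C,\Qoppa)$. Since $\Omega^\infty\widetilde\Qoppa(jx)=\Omega^\infty\Qoppa(x)$, the functor $j$ gives a natural section of $\Pn(\epsilon)$.

\begin{prop}\label{prop: retract}
The spectrum $\tau_{\geq0}\LL(\C,\Qoppa)$ is a retract of $|\tau_{\geq0}\LL(W\rho_\bullet(\C,\Qoppa))|$.
\end{prop}
\begin{proof}
The canonical map $\Pn\to\Omega^\infty\LL$ factors as $\Pn\to\Pn W\to\Omega^\infty\LL W\to\Omega^\infty\LL$. Evaluating on $\rho_\bullet(\C,\Qoppa)$ and realising gives maps of $\Einf$-groups
\[
|\Pn\rho_\bullet(\C,\Qoppa)|\longrightarrow|\Omega^\infty\LL W\rho_\bullet(\C,\Qoppa)|\longrightarrow|\Omega^\infty\LL\rho_\bullet(\C,\Qoppa)|=|\Pn\rho_\bullet\rho_\bullet(\C,\Qoppa)|.
\]
The composite is the inclusion of one edge of a bisimplicial space. The inclusion of the other edge is an equivalence because $\LL\rho_\bullet$ is constant. The symmetry $\rho_k\rho_l\simeq\rho_l\rho_k$ exchanges the two edges, so the composite is an equivalence. Now pass to connective spectra.
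\end{proof}

\begin{prop}\label{prop: class}
Let $\C$ be a small stable category with duality. Then $\LL^q(\C)\in\calK$ in each of the following cases.
\begin{enumerate}[label={(\alph*)}]
\item $\calK$ is the localising subcategory generated by $H\bbZ$ and $\KO\half$.
\item $\calK$ consists of the spectra $Y$ with $Y\half=0$, and the mapping spectra of $\C$ are rationally trivial.
\end{enumerate}
\end{prop}
\begin{proof}
In case (a), $\calK$ contains every bounded above spectrum $Y$, because $Y=\colim_k\tau_{\geq-k}Y$. So in both cases $\calK$ is closed under colimits, retracts and truncations. We first show that $\LL(W(\C,\Qoppa^q))\in\calK$, by treating its quadratic and normal parts.

\emph{The quadratic part.} The cofibre in \ref{L2} is an $H\bbZ$-module whose homotopy groups are killed by $2$, so we may replace $W\C$ by its idempotent completion. This is the filtered union of the thick subcategories generated by the self-dual objects $ja$, where $a=x\oplus\D x$. Each of these is $\Perf(R)$ for the connective ring $R=\tau_{\geq0}\map(a,a)$, with a duality as in \ref{L3}. By \ref{L1} and \ref{L3} it suffices to show that $\LL^q(\pi_0R;\pi_0M)\in\calK$.

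In case (a), \ref{L4} shows that $\LL^s(\bbZ)\in\calK$, since the fibre of $\LL^s(\bbZ)\to\LL^s(\bbZ)\half$ is an $H\bbZ$-module. Hence every $\LL^s(\bbZ)$-module lies in $\calK$. In case (b), $\pi_0R$ is a $\bbZ/m$-algebra for some $m\geq1$. Multiplication by an integral quaternion of norm $m-1$ is an isometry between the standard form on $(\bbZ/m)^4$ and its negative. So $8=0$ in $\LL^s_0(\bbZ/m)$, and we conclude by \ref{L4}.

\emph{The normal part.} Write $Y=\B(x,x)$. The linear part of $W(\C,\Qoppa^q)$ has at $jx$ the value
\[
\cofib\bigl((\tau_{\geq0}Y)_{hC_2}\to\tau_{\geq0}(Y_{hC_2})\bigr)\simeq\fib\bigl((\tau_{<0}Y)_{hC_2}\to\tau_{<0}(Y_{hC_2})\bigr).
\]
This is built from bounded above spectra by colimits. It also vanishes after inverting $2$, because homotopy orbits then commute with truncation. So it lies in $\calK$ in both cases. By exactness all values of the linear part lie in $\calK$, and hence so does $\Theta$. By \eqref{eq: two sequences} and Theorem \ref{thm: normal}, so does $\LL^\nor(W(\C,\Qoppa^q))$.

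Now each $\rho_k(\C,\Qoppa^q)$ has zero linear part, and in case (b) it has rationally trivial mapping spectra. So the above applies to it, and Proposition \ref{prop: retract} gives $\tau_{\geq0}\LL^q(\C)\in\calK$. Replacing $\D$ by $\Sigma^k\D$ replaces $\LL^q(\C)$ by its $k$-fold suspension. Hence $\tau_{\geq-k}\LL^q(\C)\in\calK$ for all $k$, and we pass to the colimit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: C}]
Part (1) is case (a), together with the fact that $\KO\half_{(2)}$ is rational. For (2), the kernel of $\C\to\C_\bbQ$ is closed under the duality and has rationally trivial mapping spectra. The quadratic structures make this a Poincar\'e--Verdier sequence, because left Kan extension preserves the vanishing of the linear part. Apply \ref{L1} and case (b).
\end{proof}

\subsection{The L-Theory of Brown--Comenetz Duality}

We now prove Theorem \ref{thm: D}. The objects of $\T$ are the spectra whose total homotopy is a finite $2$-group.\footnote{We recall the $\LL$-theory of such spectra being considered in talks of Johnson-Freyd and Reutter on topological field theories, but we know of no written account.} Write $IY=\map(Y,I)$ and $\Sym^2x=(x\otimes x)_{hC_2}$. On $\T$ we have
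\[
\D x=Ix,\qquad\B(x,y)=I(x\otimes y),\qquad\Qoppa^s(x)=I\Sym^2x .
\]
We shall see that the symmetric $\LL$-theory is small and that the normal $\LL$-theory is large.

\begin{lem}\label{lem: odd}
$\LL^s_m(\T)=0$ for odd $m$.
\end{lem}
\begin{proof}
Write $m=1-2k$. A class is represented by an object $x$ and a character $q$ of $\pi_{2k-1}\Sym^2x$ which induces an equivalence $x\simeq\Sigma^{2k-1}Ix$. Let $w=\tau_{\geq k}x$. The spectrum $\Sym^2w$ is $2k$-connective, so $q$ vanishes on $w$. On homotopy groups one sees that $x\simeq\Sigma^{2k-1}Ix\to\Sigma^{2k-1}Iw$ is the truncation $x\to\tau_{<k}x$. So $w$ is a Lagrangian.
\end{proof}

For a spectrum $x$, let $\delta\colon\Omega x\to\Omega(x\otimes x)^{tC_2}\to\Sym^2x$ be the Tate diagonal followed by the boundary map. The Segal conjecture, in the form of \cite[Theorem III.1.7]{NS18}, says that the Tate diagonal of a bounded below spectrum is its $2$-completion. So for $x\in\T$ there is a natural fibre sequence
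\begin{equation}\label{eq: segal}
\Omega x\xrightarrow{\ \delta\ }\Sym^2x\longrightarrow(x\otimes x)^{hC_2}.
\end{equation}

\begin{lem}\label{lem: linear}
The map $I\delta\colon\Qoppa^s(x)\to I\Omega x=\map(x,\Sigma I)$ exhibits its target as the linear part of $\Qoppa^s$.
\end{lem}
\begin{proof}
The linear part is the first Goodwillie approximation, so
\[
\Lambda(x)=\colim_k\Omega^k\Qoppa^s(\Omega^kx)=\colim_kI(\Sigma^k\Sym^2\Omega^kx).
\]
For each of the three functors $F$ in \eqref{eq: segal}, consider the tower $\Sigma^kF(\Omega^kx)$. The first tower is constant. The third has zero limit, because the transition maps of $\Sigma^k(\Omega^kx\otimes\Omega^kx)$ are null on underlying spectra. So $\delta$ induces an equivalence $\Omega x\simeq\lim_k\Sigma^k\Sym^2\Omega^kx$. Each homotopy group of each spectrum here is a finite $2$-group, and a tower of finite groups with finite limit is pro-isomorphic to that limit. Hence $I$ takes this limit to a colimit.
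\end{proof}

\begin{prop}\label{prop: normal T}
$\LL^\nor(\T,\Qoppa^s)$ has $\Sigma I$ as a retract, and it has no homotopy above degree $2$.
\end{prop}
\begin{proof}
By Lemma \ref{lem: linear}, an object of $\J$ is a map $\gamma\colon y\to\Sigma I$ with $y\in\T$. With $x=Iy$, this is the same as a map $u\colon S^{-1}\to x$.

We have $I=\colim_ky_k$, where $y_k=\tau_{\geq-k}\fib(2^k\colon I\to I)$ lies in $\T$ and has no homotopy in positive degrees. Objects of $\T$ have finite skeleta, so mapping out of them commutes with this colimit. Thus $\Lambda=\colim_k\Sigma y_k$ in $\Ind(\T)$, and the $\Sigma y_k$ are cofinal in $\J$. This has two consequences. First, each $I\Sigma y_k$ is $(-1)$-connective, so $\Gamma=\colim_kI\Sym^2(I\Sigma y_k)$ has no homotopy above degree $2$. Second, the maps
\[
I\Omega u\colon\Lambda(x)=I\Omega x\longrightarrow IS^{-2}=\Sigma^2I,
\]
which identify with $\Sigma\gamma\colon\Sigma y\to\Sigma^2I$, induce an equivalence $\Theta=\colim_\J\Lambda(x)\simeq\Sigma^2I$.

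We claim that $\ell-b\colon\Gamma\to\Sigma^2I$ is null. Then $\N\simeq\Gamma\oplus\Sigma I$, and the proposition follows from Theorem \ref{thm: normal}. A map to $\Sigma^2I$ is null if it vanishes on $\pi_2$, so we may restrict to a single term $\Qoppa^s(x)=I\Sym^2x$. There $\ell$ is evaluation at the class $\delta\circ\Omega u\in\pi_{-2}\Sym^2x$, and $b$ is, up to sign, evaluation at the class of $u\otimes u$. By naturality, both classes are images under $\Sym^2u$ of the corresponding classes in $\pi_{-2}\Sym^2S^{-1}=\bbZ/2$. The second of these is the generator. It remains to see that $\delta\colon S^{-2}\to\Sym^2S^{-1}$ is nonzero.

The Tate diagonal gives a transformation $z\to(H\bbF_2\otimes z\otimes z)^{tC_2}$ of exact functors of the spectrum $z$. At $z=\bbS$ it is the unit of $H\bbF_2^{tC_2}$, which is nonzero. So it is nonzero at $z=S^{-1}$, where it is a class in $\widehat H^{-1}(C_2;\bbF_2)$. The boundary map from this group to $H_0(C_2;\bbF_2)$ is injective. Hence $\delta$ has nonzero Hurewicz image.
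\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: D}]
Choose a retraction $r\colon\LL^\nor(\T,\Qoppa^s)\to\Sigma I$. Its restriction to $\LL^s(\T)$ is determined by a character of $\LL^s_1(\T)$, so it is null by Lemma \ref{lem: odd}. Thus $r$ factors through $\LL^\nor(\T,\Qoppa^s)\to\Sigma\LL^q(\T)$, and $I$ is a retract of $\LL^q(\T)$. The latter spectrum is $2$-local by Proposition \ref{prop: class}.

If $0\neq\alpha\in\pi_k\bbS_{(2)}$, choose $\chi\in\pi_{-k}I=\Hom(\pi_k\bbS_{(2)},\bbZ/2^\infty)$ with $\chi(\alpha)\neq0$. Then $\alpha\chi\neq0$ in $\pi_0I$. Finally, $\LL^q_{-1}(\T)$ contains $\pi_{-1}I=\bbZ/2$, while $\LL^q_m(\T)=0$ for all odd $m\geq3$ by Lemma \ref{lem: odd} and Proposition \ref{prop: normal T}. This excludes every period.
\end{proof}

\section{Applications to Chromatic Localisations}

Theorem \ref{thm: C} controls the quadratic part of $\LL$-theory. For the normal part we use Kuhn's theorem \cite{Kuh04} that the norm induces an equivalence $\LTn(Y_{hC_2})\simeq(\LTn Y)^{hC_2}$ for every spectrum $Y$ with $C_2$-action. As in his splitting of Goodwillie towers, this splits the first sequence of \eqref{eq: two sequences}. On the complementary summand $\ell$ is invertible and $b$ is zero.

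\begin{prop}\label{prop: tate}
Let $\calL$ be either $\LTn$ or the functor $(-)\half$. Then the composite $\N\to\Gamma\xrightarrow{\tilde b}\Theta^{hC_2}$ induces an equivalence $\calL\N\simeq(\calL\Theta)^{hC_2}$.
\end{prop}
\begin{proof}
Let $F$ be the fibre of the map $\calL\Gamma\to(\calL\Theta)^{hC_2}$ induced by $\tilde b$. The restriction of this map to $\calL(\Theta_{hC_2})$ is the norm, which is an equivalence in both cases. So $\ell\colon F\to\calL\Theta$ is an equivalence by \eqref{eq: two sequences}. The map $b\colon\calL\Gamma\to\calL\Theta$ factors through $(\calL\Theta)^{hC_2}$, so it is null on $F$. Hence $\ell-b\colon F\to\calL\Theta$ is an equivalence. Its fibre is also the fibre of $\calL\N\to(\calL\Theta)^{hC_2}$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm: A} and \ref{thm: B}}

\begin{proof}[Proof of Theorem \ref{thm: A}]
Define $\theta$ as the composite $\LL\to\LL^\nor\simeq\N\to\Theta^{hC_2}$.
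\begin{enumerate}
\item For admissible $(p,n)$, both $H\bbZ$ and $\KO\half$ are $T(n)$-acyclic. By Theorem \ref{thm: C}(1), $\LL\to\LL^\nor$ is then a $T(n)$-equivalence. Apply Proposition \ref{prop: tate}.
\item On $\C_\bbQ$ the quadratic and symmetric structures agree, so there is a natural map $\LL(\C,\Qoppa)\to\LL^s(\C)\to\LL^s(\C_\bbQ)\simeq\LL^q(\C_\bbQ)$. By Theorem \ref{thm: C}(2), its restriction to $\LL^q(\C)$ is an equivalence after inverting $2$. So $\LL(\C,\Qoppa)\half\simeq\LL^q(\C_\bbQ)\half\oplus\LL^\nor(\C,\Qoppa)\half$, and Proposition \ref{prop: tate} identifies the second summand.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: B}]
By Lemma \ref{lem: theta}(2), $\Theta(f)$ is a $T(n)$-equivalence, and hence so is $\Theta(f)_{hC_2}$. In the admissible case we conclude by Theorem \ref{thm: A}(1). Otherwise we use Theorem \ref{thm: A}(2), noting that $\LL^q(\C_\bbQ)\half\to\LL^q(\C'_\bbQ)\half$ is an equivalence by \ref{L2}.

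For the statement about rings, $\Perf(A)\to\Perf(\LTn A)$ is a $T(n)$-equivalence on the endomorphisms of $A$. By a thick subcategory argument, it is one on all mapping spectra. The induced structure has linear part $f_!\Lambda$ by Remark \ref{rem: induced}.
\end{proof}

\subsection{Proof of Theorem \ref{thm: G}}

Limits and colimits in $\Catp$ are computed on underlying stable categories. The structure on a colimit is the colimit of the left Kan extensions, and the structure on a limit is the limit of the restrictions \cite[\S6.1]{CDHI}. By Theorem \ref{thm: A}(1), it is enough to prove parts (1) and (2) with $\Theta$ in place of $\LL$.

\begin{proof}[Proof of part (1)]
Let $(\C,\Qoppa)$ be the colimit, with structure maps $i_s$. Then $\Lambda=\colim_si_{s!}\Lambda_s$, and the functors $i_s^*$ identify $\Ind(\C)$ with $\lim_s\Ind(\C_s)$. By the Yoneda lemma, every $u\in\Ind(\C)$ satisfies $u\simeq\colim_si_{s!}i_s^*u$. Since $S$ is a space, the $\Lambda_s$ form an object $u$ of this limit. It follows that $u\simeq\Lambda$, so the maps $\Lambda_s\to i_s^*\Lambda$ are equivalences. By Lemma \ref{lem: theta}(1), the assembly map is a composite of equivalences
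\[
\colim_s\langle\Lambda_s,\Lambda_s\rangle\simeq\colim_s\langle\Lambda_s,i_s^*\Lambda\rangle\simeq\colim_s\langle i_{s!}\Lambda_s,\Lambda\rangle\simeq\langle\Lambda,\Lambda\rangle.\qedhere
\]
\end{proof}

This argument shows that $\LL^\nor$ preserves colimits over spaces integrally. For visible $\LL$-theory such excision results go back to Weiss and to Weiss--Williams; see \cite{WW14}.

\begin{proof}[Proof of part (2)]
Let $V$ be a finite spectrum of type $n$. If $Y$ is $\Lnf$-local, then $V\otimes Y\simeq V\otimes\LTn Y$. Limits and colimits over a $\pi$-finite space $P$ agree in $T(n)$-local spectra \cite{CSY22}. It follows that $V\otimes\lim_P\simeq V\otimes\colim_P$ on diagrams of $\Lnf$-local spectra. As $\Lnf$ is smashing,
\begin{equation}\label{eq: ambi}
V\otimes\lim\nolimits_P\ \text{ preserves colimits of $P$-indexed diagrams of $\Lnf$-local spectra.}
\end{equation}
Moreover $\Qoppa_s$ and all objects of $\Ind(\C_s)$ take $\Lnf$-local values. Call a map a \emph{$V$-equivalence} if it becomes an equivalence after tensoring with $V$.

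Let $(\C,\Qoppa)$ be the limit, with projections $e_s\colon x\mapsto x_s$. We have $\Qoppa(x)=\lim_s\Qoppa_s(x_s)$ and $\B(x,x)=\lim_s\B_s(x_s,x_s)$. Applying \eqref{eq: ambi} to homotopy orbits shows that
\begin{equation}\label{eq: lim linear}
\Lambda(x)\longrightarrow\lim\nolimits_s\Lambda_s(x_s)
\end{equation}
is a $V$-equivalence. For $u,v\in\Ind(\C)$ the map
\begin{equation}\label{eq: lim pairing}
\langle u,v\rangle\longrightarrow\lim\nolimits_s\langle e_{s!}u,e_{s!}v\rangle
\end{equation}
is also a $V$-equivalence. Indeed, it is an equivalence for $u,v\in\C$, and by \eqref{eq: ambi} both sides preserve colimits in each variable after tensoring with $V$.

Let $w_s=\cofib(e_{s!}\Lambda\to\Lambda_s)$. These form an object $w$ of $\lim_s\Ind(\C_s)$. Comparing \eqref{eq: lim linear} with \eqref{eq: lim pairing} for $u=\D x$ and $v=\Lambda$, we find that
\[
V\otimes\map(x,w)=V\otimes\lim\nolimits_sw_s(x_s)=0\qquad\text{for all }x\in\C.
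\]
Fix $s\in S$ and $c\in\C_s$. Let $x\in\lim_t\Ind(\C_t)$ be the image of $V\otimes c$ under the left adjoint to evaluation at $s$. Then $x_t=V\otimes\colim_{\lambda\in P}\lambda_*c$, where $P$ is the $\pi$-finite space of paths from $s$ to $t$. By \eqref{eq: ambi} for the dual $V^\vee$, the functor $\map(x_t,-)=V^\vee\otimes\lim_P\map(\lambda_*c,-)$ preserves colimits. So $x_t$ is compact, and it lies in $\C_t$ by idempotent completeness. Thus $x\in\C$, and
\[
0=V\otimes\map(x,w)=V\otimes V^\vee\otimes w_s(c).
\]
Since $V$ is a retract of $V\otimes V^\vee\otimes V$, we get $V\otimes w_s(c)=0$. So $e_{s!}\Lambda\to\Lambda_s$ is objectwise a $V$-equivalence.

Taking $u=v=\Lambda$ in \eqref{eq: lim pairing}, we conclude that $\Theta(\C,\Qoppa)\to\lim_s\Theta(\C_s,\Qoppa_s)$ is a $V$-equivalence. So is the further map to $\lim_s\LTn\Theta(\C_s,\Qoppa_s)$. The composite is thus a $T(n)$-equivalence with $T(n)$-local target.
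\end{proof}

\begin{proof}[Proof of part (3)]
For a stable category with duality $\C$, the functor $\B$ is itself a Poincar\'e structure on $\C\times\C$. The result is equivalent to the hyperbolic category of $\C$, so its $\LL$-theory is zero. The symmetry of $\B$ lets $C_2$ act by exchanging the factors. The limit of this action is $\C$ with the structure $x\mapsto\B(x,x)^{hC_2}=\Qoppa^s(x)$. Now take $\C=\Perf(E)$ for a Lubin--Tate theory $E$ of height $n+1$. By Theorem \ref{thm: E}(2), $\LTn\LL^s(E)\neq0$.
\end{proof}

\appendix

\section{The Formula for Normal L-Theory}\label{appendix}

We prove Theorem \ref{thm: normal}. The argument is a categorical form of the description of relative $\LL$-groups by the normal complexes of Ranicki \cite{Ran92} and the chain bundles of Weiss \cite{Wei85}.

We use the arrow category $\Ar(\C,\Qoppa)$ of \cite[\S\S2.3--2.4]{CDHI}. Its objects are maps $z\to w$ in $\C$, with
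\[
\Qoppa_{\mathrm{ar}}(z\to w)=\Qoppa(z)\times_{\B(z,z)}\B(z,w),\qquad\D(z\to w)=(\D w\to\D z).
\]
Its linear part is $\Lambda(z)$, since the diagonal of a bilinear functor has zero linear part. It is equivalent to the metabolic category of $\Qoppa^{[1]}=\Sigma\Qoppa$, and it sits in a natural Poincar\'e--Verdier sequence
\begin{equation}\label{eq: metabolic}
(\C,\Qoppa)\xrightarrow{\ x\mapsto\mathrm{id}_x\ }\Ar(\C,\Qoppa)\xrightarrow{\ \cofib\ }(\C,\Qoppa^{[1]}).
\end{equation}
The algebraic Thom isomorphism identifies $\Pn\Ar(\C,\Qoppa)$ naturally with the space of pairs $(z,q)$ with $q\in\Omega^\infty\Qoppa(z)$. The arrow corresponding to $(z,q)$ is $b(q)\colon z\to\D z$.

\begin{lem}\label{lem: N invariant}
The functor $\N$ sends Poincar\'e--Verdier sequences to fibre sequences and vanishes on $\Ar(\C,\Qoppa)$. The simplicial spectrum $\N(\rho_\bullet(\C,\Qoppa))$ is constant.
\end{lem}
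\begin{proof}
By \eqref{eq: two sequences} it suffices to prove these claims for $\Theta$.

Consider a Poincar\'e--Verdier sequence with inclusion $i$, projection $g$ and middle linear part $\Lambda$. The outer linear parts are $i^*\Lambda$ and $g_!\Lambda$. Lemma \ref{lem: theta}(1) identifies
\[
\langle i^*\Lambda,i^*\Lambda\rangle\longrightarrow\langle\Lambda,\Lambda\rangle\longrightarrow\langle g_!\Lambda,g_!\Lambda\rangle
\]
with the result of applying $\langle\Lambda,-\rangle$ to the fibre sequence $i_!i^*\Lambda\to\Lambda\to g^*g_!\Lambda$. In both sequences the null-homotopy comes from $g_!i_!=0$.

The linear part of $\Ar(\C,\Qoppa)$ is the colimit over $\J$ of the objects $(y\to0)$. The pairing of two such objects is $\map((0\to\D y),(y'\to0))=0$, so $\Theta$ vanishes on $\Ar(\C,\Qoppa)$.

The constant diagram functor $c\colon\C\to\rho_k\C$ is fully faithful, because the indexing poset is weakly contractible. Its left adjoint is the colimit. So $c_!\Lambda(z)=\Lambda(\colim_Uz_U)=\lim_U\Lambda(z_U)$, which is the linear part of $\rho_k(\C,\Qoppa)$. Apply Lemma \ref{lem: theta}(2) with $E=\bbS$.
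\end{proof}

\begin{defn}
Let $\Nor(\C,\Qoppa)$ be the category of arrows in $\C$ with the structure
\[
\Qoppa_\nor(z\to w)=\Qoppa_{\mathrm{ar}}(z\to w)\times_{\Lambda(z)}\Lambda(w).
\]
\end{defn}

This differs from $\Qoppa_{\mathrm{ar}}$ by an exact functor, so it is Poincar\'e with the same duality. It is built from $\Qoppa$, $\B$ and $\Lambda$ by finite limits, so $\Nor\rho_k\simeq\rho_k\Nor$ naturally in $[k]$.

\begin{lem}\label{lem: Nor}
There is a natural equivalence $\LL(\Nor(\C,\Qoppa))\simeq\LL^\nor(\C,\Qoppa)$. The space $\Pn\Nor(\C,\Qoppa)$ is naturally the space of triples $(y,\gamma,\nu)$ with $(y,\gamma)\in\J$ and $\nu\in\Omega^\infty\N(y,\gamma)$.
\end{lem}
\begin{proof}
The structure $\Qoppa_\nor$ restricts to $\Qoppa$ on the identity arrows. The Verdier quotient by these is the cofibre functor, whose left adjoint is $x\mapsto(\Omega x\to0)$. So the left Kan extension of $\Qoppa_\nor$ to the quotient is
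\[
x\mapsto\Qoppa_\nor(\Omega x\to0)=\fib\bigl(\B(\Omega x,\Omega x)_{hC_2}\to\B(\Omega x,\Omega x)\bigr).
\]
It follows that $\Qoppa^q\to\Qoppa$ induces a map of Poincar\'e--Verdier sequences which is an equivalence on quotients. By \ref{L1}, $\LL^\nor(\C,\Qoppa)$ is therefore the cofibre of $\LL(\Nor(\C,\Qoppa^q))\to\LL(\Nor(\C,\Qoppa))$. The source vanishes, since $\Nor(\C,\Qoppa^q)=\Ar(\C,\Qoppa^q)$ is metabolic.

By the Thom isomorphism, a Poincar\'e object of $\Nor(\C,\Qoppa)$ consists of a pair $(z,q)$, a point $\gamma\in\Omega^\infty\Lambda(\D z)$, and a path from $\ell(q)$ to $b(q)^*\gamma$. Put $y=\D z$. Then $b(q)^*\gamma=\gamma_*b(q)$, so $q$ and the path together form a point of $\Omega^\infty\N(y,\gamma)$.
\end{proof}

The maps $\N(y,\gamma)\to\N(\C,\Qoppa)$ now give a natural map $\Pn\Nor\to\Omega^\infty\N$. By the two lemmas we obtain a natural map
\[
\phi\colon\Omega^\infty\LL^\nor(\C,\Qoppa)\simeq|\Pn\Nor\rho_\bullet(\C,\Qoppa)|\longrightarrow|\Omega^\infty\N\rho_\bullet(\C,\Qoppa)|\simeq\Omega^\infty\N(\C,\Qoppa).
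\]

\begin{lem}\label{lem: pi0}
The map $\phi$ is bijective on $\pi_0$.
\end{lem}
\begin{proof}
We have $\pi_0\N(\C,\Qoppa)=\colim_\J\pi_0\N(y,\gamma)$ as sets, so $\phi$ is surjective on $\pi_0$. For injectivity, let $g\colon(y,\gamma)\to(y',\gamma')$ be a map in $\J$ and let $\nu\in\pi_0\N(y,\gamma)$. It suffices to show that $(y,\gamma,\nu)$ and $(y',\gamma',g_*\nu)$ are the two faces of a triple in $\rho_1(\C,\Qoppa)$.

The objects of $\rho_1\C$ are spans $z_0\leftarrow z_{01}\to z_1$, and the faces are the evaluations $\ev_0$ and $\ev_1$. The dual of such a span is $\D z_0\leftarrow\D z_0\times_{\D z_{01}}\D z_1\to\D z_1$. Consider
\[
\hat y=(y\xleftarrow{\ =\ }y\xrightarrow{\ g\ }y'),\qquad\D\hat y=(\D y\xleftarrow{\ \D g\ }\D y'\xrightarrow{\ =\ }\D y').
\]
There is a map $(g,g,\mathrm{id})\colon\hat y\to cy'$ to the constant span, and we let $\hat\gamma$ be the pullback of $c\gamma'$ along it. For $F=\Qoppa$ or $\Lambda$, the corresponding functor on $\rho_1\C$ has the value $F(\D y)\times_{F(\D y')}F(\D y')\simeq F(\D y)$ at $\D\hat y$. So $\ev_0\colon\N(\hat y,\hat\gamma)\to\N(y,\gamma)$ is an equivalence, and $\nu$ lifts to a class $\hat\nu$.

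On $\N(cy',c\gamma')$ the two evaluations agree, since both are inverse to the equivalence induced by $c$. Naturality along $\hat y\to cy'$ then gives $\ev_1\hat\nu=g_*\ev_0\hat\nu=g_*\nu$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: normal}]
Let $F$ be either $\LL^\nor$ or $\N$. Then $F$ preserves finite products, and it sends \eqref{eq: metabolic} to a fibre sequence with zero middle term. For $\N$ this is Lemma \ref{lem: N invariant}. For $\LL^\nor$ it follows from \ref{L1}, because passing to quadratic structures turns \eqref{eq: metabolic} into the same sequence for $\Qoppa^q$. So $F(\C,\Qoppa)\simeq\Omega F(\C,\Qoppa^{[1]})$ naturally.

By semiadditivity, $\phi$ is a natural map of connective spectra $\tau_{\geq0}\LL^\nor\to\tau_{\geq0}\N$. Being natural, it commutes with the maps $\tau_{\geq0}F(\C,\Qoppa)\to\Omega\tau_{\geq0}F(\C,\Qoppa^{[1]})$ induced by \eqref{eq: metabolic}. Thus $\pi_k\phi$ for $\Qoppa$ identifies with $\pi_0\phi$ for $\Qoppa^{[-k]}$, and $\phi$ is an equivalence by Lemma \ref{lem: pi0}. Finally $F(\C,\Qoppa)\simeq\colim_k\Omega^k\tau_{\geq0}F(\C,\Qoppa^{[k]})$ for both functors, so $\phi$ induces a natural equivalence $\LL^\nor\simeq\N$.
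\end{proof}

\end{document}
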